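\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}{\mathsf{op}}
\newcommand{\too}{\longrightarrow}
\newcommand{\KMM}{\mathrm{KMM}_k}
\newcommand{\KMMloc}{\mathrm{KMM}^{\mathsf{loc}}_k}
\newcommand{\Mloc}{\mathrm{Mot}^{\mathsf{loc}}_k}
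\newcommand{\NChow}{\mathrm{NChow}_k}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Collapse of the weight structure on noncommutative motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tabuada constructed a weight structure on Kontsevich's noncommutative mixed
motives, defined through connective $K$-theory, whose heart consists of the
noncommutative Chow motives. We prove that over any field this heart is itself
triangulated: it is equivalent to the whole category of mixed motives defined
through nonconnective $K$-theory. In particular, the conjectured extension of
the weight structure to localizing motives does not exist. As applications we
obtain smooth proper dg categories with nonzero negative $K$-groups, a negative
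answer to Orlov's geometric realization question, and counterexamples to the
noncommutative Weil conjecture, nilpotence conjecture and standard conjecture of
type~$D$.
\end{abstract}

\maketitle

\section{Weight structure and localization}

Tabuada \cite{Weight} equipped Kontsevich's category $\KMM$ of noncommutative
mixed motives with a bounded non-degenerate weight structure $w$, in the sense of
Bondarko \cite{Bondarko}. He also showed that a natural functor
$\Phi\colon\NChow\to\KMM$ identifies the noncommutative Chow motives with its
heart. The morphisms of $\KMM$ are given by \emph{connective} $K$-theory, and this
is where the orthogonality axiom comes from.

There is a second version of the category, which satisfies localization. Let $U$
be the universal localizing invariant of dg categories over $k$, with values in
$\Mloc$. Let $\KMMloc\subset\Mloc$ be the thick subcategory generated by the
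motives of the smooth proper dg categories \cite[\S8.2]{CT}. The universal
property of additive motives gives a symmetric monoidal triangulated functor
$R\colon\KMM\to\KMMloc$. By \cite[Thm.~4.3.2]{Bondarko}, Tabuada's theorem carries
over to $\KMMloc$ if and only if the negative $K$-groups of all smooth proper dg
categories vanish. They do vanish for admissible subcategories of smooth projective
varieties; for a further case, due to Cisinski, see the discussion after
\cite[Conj.~4.25]{Blanc}. Blumberg has even conjectured that the category of all
localizing motives has a weight structure with the smooth proper dg categories as
its heart; see the last section of \cite{Fontes}. Over a field, we prove that the
opposite extreme holds.

\begin{theorem}\label{thm:main}
Let $k$ be a field.
\begin{itemize}
\item[(i)] The functor $R\circ\Phi\colon\NChow\to\KMMloc$ is an equivalence. In
other words, every object of $\KMMloc$ is a direct summand of $U(\cC)$ for a single
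smooth proper dg category $\cC$. In particular, the heart of $w$ is a triangulated
category.
\item[(ii)] There are a $\otimes$-invertible object $S$ in the heart of $w$ and a
morphism $\tau\colon\one[1]\to S$ such that $R$ identifies $\KMMloc$ with the
Verdier quotient of $\KMM$ by the thick $\otimes$-ideal generated by $\cone(\tau)$.
\item[(iii)] No triangulated subcategory of $\Mloc$ containing $\KMMloc$ has a
weight structure for which the motives of all smooth proper dg categories lie in
the heart, or even in a fixed bounded range of weights.
\end{itemize}
\end{theorem}

Item (i) says that every noncommutative mixed motive becomes pure once localization
is imposed. The coefficients are integral. The words ``direct summand'' cannot be
removed: the Hochschild homology of a smooth proper dg category is self-dual
\cite{Shklyarov}, and that of $\one[1]$ is not. Item (ii) says that the passage from
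$\KMM$ to $\KMMloc$ consists of inverting a single morphism, which relates two
consecutive weights. Item (iii) disproves the $k$-linear form of Blumberg's
conjecture.

The proof constructs new smooth proper dg categories, modelled on the Fukaya
category of a closed surface of large genus. Our building blocks are the partially
wrapped categories of Haiden, Katzarkov and Kontsevich \cite{HKK}, with twisted
coefficients; compare Kartal's mapping tori \cite{Kartal} and the recent work of
Mamaev \cite{Mamaev}. The idea of gluing such blocks along boundary cylinders, as one
glues open subschemes, is due to Seidel \cite{Seidel}, Lee \cite{Lee} and
Pascaleff--Sibilla \cite{PS}. Without coefficients the outcome is only periodically
graded, because the Euler characteristic of the surface is nonzero. On the other
hand, the autoequivalences of an abelian variety form a nontrivial central extension
by the shifts, by Mukai \cite{Mukai} and Orlov \cite{OrlovAb}. The new point is that
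the second phenomenon can be made to cancel the first. The resulting category is
$\bbZ$-graded, and the $0$-th homology of the surface survives in its $K_{-1}$. The
proofs are algebraic and use no symplectic geometry.

\section{Negative $K$-theory}

Orlov asked whether every smooth proper dg category is an admissible subcategory of
$\perf(X)$ for some smooth projective variety $X$ \cite[Question~4.4]{Orlov}. The
answer is no, over every field.

\begin{theorem}\label{thm:K}
Let $k$ be a field. For every $m\geq1$ there is a smooth proper dg category $\cC_m$
with the following properties.
\begin{itemize}
\item[(i)] The group $\bbZ$ is a direct summand of $K_{-m}(\cC_m)$.
\item[(ii)] For every dg category $\cB$, the group $K_{-m}(\cB)$ is naturally a direct
summand of $K_0(\cC_m^\op\otimes\cB)$.
\item[(iii)] There is no fully faithful quasi-functor $\cC_m\to\perf(X)$ with $X$ a
smooth proper $k$-scheme.
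\item[(iv)] The category $\perf(\cC_1)$ has no bounded $t$-structure.
\end{itemize}
\end{theorem}

\begin{remark}
By base change, item (i) excludes the weight structure on the localizing category
over every nonzero commutative ring which contains a field. Our construction needs an
elliptic curve, and we do not treat the base ring $\bbZ$. We also do not decide
whether $\KMMloc$ contains every dualizable object of $\Mloc$, a category shown to be
rigid by Efimov \cite{Efimov}.
\end{remark}

\section{Conjectures on pure motives}

Several conjectures predict that a smooth proper dg category $\cC$ behaves like a
smooth projective variety. In characteristic zero, the standard conjecture
$D_{\mathrm{nc}}(\cC)$ of \cite{MT} says that numerically trivial classes in
$K_0(\cC)_{\mathbb Q}$ have zero Chern character in periodic cyclic homology. The
nilpotence conjecture $V_{\mathrm{nc}}(\cC)$ of \cite{BMT} says that they are
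$\otimes$-nilpotent. Over $\mathbb F_q$, the Weil conjecture $W_{\mathrm{nc}}(\cC)$,
envisioned by Kontsevich and formulated in \cite{Weil}, says in particular that the
eigenvalues of the cyclotomic Frobenius on $TP_1(\cC)[1/p]$ have absolute value
$q^{1/2}$.

\begin{theorem}\label{thm:conj}
\begin{itemize}
\item[(i)] Over every field of characteristic zero there is a smooth proper dg
category $\cC$ for which $D_{\mathrm{nc}}(\cC)$ and $V_{\mathrm{nc}}(\cC)$ are false.
\item[(ii)] Over every finite field there is a smooth proper dg category $\cC$ for
which $W_{\mathrm{nc}}(\cC)$ is false.
\end{itemize}
\end{theorem}

These examples have no bearing on the classical conjectures for varieties.

\section{Proofs}

From now on $k$ is a field. A \emph{category} is a small dg category over $k$, which we
identify with its dg category of perfect modules. Functors are quasi-functors, fibre
products are homotopy fibre products, and $\Ind$ denotes the category of all dg
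modules. A \emph{localization} is a dg quotient followed by idempotent completion. A
functor and the morphism of motives it induces have the same name. We use the
following standard facts.

\begin{itemize}
\item[(F1)] The functor $U$ is symmetric monoidal. It sends localization sequences to
triangles and semi-orthogonal decompositions to direct sums, and it is additive on
triangles of functors. If $\cA$ is smooth and proper, then $U(\cA)$ is dual to
$U(\cA^\op)$ and
\[
\Hom(U(\cA),U(\cB)[-m])\simeq K_m(\cA^\op\otimes\cB)\qquad(m\in\bbZ)
\]
for all $\cB$. Here $K$ is nonconnective $K$-theory, and a functor corresponds to the
class of its bimodule. See \cite[\S\S4, 7, 8]{CT}.
\item[(F2)] A gluing of smooth proper categories along perfect bimodules is smooth and
proper \cite[Thm.~3.24]{LS}. A localization of a smooth category is smooth, since its
diagonal bimodule is the image of the original one. A functor between smooth proper
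categories has both adjoints, and a smooth proper category has a Serre functor $\bbS$.
\end{itemize}

\subsection*{Proof of Theorem~\ref{thm:main}}
Step 1 provides the coefficients. Steps 2--4 construct the smooth proper categories,
Steps 5--6 study their motives, and Step 7 concludes.

\subsubsection*{Step 1: a shift which is a product of commutators}

\begin{proposition}\label{prop:shift}
There are a smooth proper category $\cD_0$, morphisms $x\colon\one\to U(\cD_0)$ and
$v\colon U(\cD_0)\to\one$ with $vx=1$, and autoequivalences $f_1,g_1,\dots,f_h,g_h$ of
$\cD_0$ such that $vf_i=v=vg_i$ for all $i$ and
\[
(g_h^{-1}f_h^{-1}g_hf_h)\cdots(g_1^{-1}f_1^{-1}g_1f_1)\simeq[4]\,.
\]
\end{proposition}

\begin{proof}
Let $(X,o)$ be an elliptic curve over $k$ and put $\cD_0=\perf(X\times X)$. Consider
the curves $\Theta_1=o\times X$, $\Theta_2=X\times o$, the diagonal $\Delta$ and the
antidiagonal $\Delta'$. Write $\theta_1,\theta_2,\delta,\delta'\in K_0(X\times X)$ for
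the classes of their structure sheaves. For a symmetric integer $2\times2$ matrix $q$
put
\[
\cL_q=\cO\bigl(q_{11}\Theta_1+q_{22}\Theta_2+q_{12}(\Theta_1+\Theta_2-\Delta)\bigr)\,.
\]
By the theorem of the cube, the pull-back of $\cO(o)$ along
$(x_1,x_2)\mapsto ax_1+bx_2$ is $\cL_q$ with $q=(a,b)^{T}(a,b)$. Hence
$u^*\cL_q\simeq\cL_{u^Tqu}$ for $u\in GL_2(\bbZ)$. The intersection form is
$\cL_q\cdot\cL_{q'}=q_{11}q'_{22}+q_{22}q'_{11}-2q_{12}q'_{12}$.

Let $\Lambda\subset K_0(X\times X)$ be the subring generated by the $[\cL_q]$. It is
stable under $GL_2(\bbZ)$ and contains $\delta'$. It is generated by
$\theta_1,\theta_2,\delta$. These three elements have square zero, and the product of
any two of them is the class of the origin. So $\Lambda$ is spanned by
$1,\theta_1,\theta_2,\delta$ and that class. Consequently, an element of $\Lambda$ is
determined by the triple $(\rk,q,\chi)$, where $\cL_q$ is its determinant. In this
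notation, put
\[
y:=2\theta_2-\delta=\delta'-2\theta_1=(0,\nu,0)\,,\qquad
\nu=\begin{pmatrix}-1&1\\1&1\end{pmatrix}.
\]
Let $\cG$ be the group of isomorphism classes of autoequivalences of $\cD_0$ which fix
$y\in K_0(\cD_0)$. It contains the following elements.
\begin{itemize}
\item The twist $T_q=\cL_q\otimes-$, whenever
$\cL_\nu\cdot\cL_q=q_{11}-q_{22}-2q_{12}$ is zero. This holds for the identity matrix
$I$ and for
$u^{-1}=\left(\begin{smallmatrix}0&1\\1&-2\end{smallmatrix}\right)$, where
$u=\left(\begin{smallmatrix}2&1\\1&0\end{smallmatrix}\right)$.
\item The functor $u^*[1]$, because $u^T\nu u=-\nu$.
\item The functor $\Psi=\mathfrak F\boxtimes\mathfrak F$, where $\mathfrak F$ is the
Fourier--Mukai transform of $X$. Indeed, $\mathfrak F(\cO_o)\simeq\cO$,
$\mathfrak F(\cO)\simeq\cO_o[-1]$ and $\mathfrak F^2\simeq(-1)^*[-1]$. Thus
$\Psi(\theta_2)=-\theta_1$ and $\Psi(\delta)=-\delta'$.
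\end{itemize}
Conjugation by $u^*[1]$ takes $T_{u^{-1}}$ to $T_u$, and $u-u^{-1}=2I$. So $T_I^2$ is a
commutator in $\cG$. Mukai's relations \cite[Thms.~2.2 and 3.13]{Mukai} give
$\Psi^4\simeq[-4]$ and $(T_I\Psi)^6\simeq[-4]$; these isomorphisms of kernels may be
checked over $\bar k$. In the abelianization of $\cG$ we therefore have
$\Psi^4=[-4]=\Psi^6$. It follows that $\Psi^2$, and then $[4]$, is trivial there. This
produces $f_i,g_i\in\cG$.

Finally, represent $-y$ by a perfect complex $E$, let $v$ be induced by
$\mathbf R\!\Hom(E,-)$, and let $x=\theta_1$. By (F1), $v$ is invariant under $\cG$. By
Riemann--Roch, $vx=-\chi(y,\theta_1)=\cL_\nu\cdot\cO(\Theta_1)=1$.
\end{proof}

\subsubsection*{Step 2: a surface with two boundary components}
Let $\cD$ be a smooth proper category. A \emph{monodromy datum} on $\cD$ consists of an
even integer $n\geq4$ and autoequivalences $b_1,\dots,b_{n-1}$, together with
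isomorphisms
\begin{equation}\label{eq:datum}
\begin{aligned}
b_{n-1}\cdots b_5b_3b_1&\simeq[2-n]\,,\\
b_{n-1}\cdots b_3b_2b_1&\simeq b_{n-2}\cdots b_4b_2\,[n-2]\,.
\end{aligned}
\end{equation}
Fix such a datum, and put $a_i=b_{i-1}\cdots b_2b_1$, with $a_1=\id$. Let $\Gamma$ be
the free group on the symbols $b_i$. Since $B\Gamma$ is a wedge of circles, $\Gamma$
acts coherently on $\cD$. By rectification \cite[Prop.~1.3.4.25]{HA} we may choose a dg
model of $\cD$ on which it acts strictly.

For a $\Gamma$-graded dg category $\cA$, let $\cA\ltimes\cD$ have as objects the pairs
$(a,E)$ with $a\in\cA$ and $E\in\cD$, and as morphism complexes
\[
\Hom((a,E),(a',E'))=\bigoplus_{\gamma\in\Gamma}\cA(a,a')_\gamma\otimes\cD(\gamma E,E')\,.
\]
Composition is that of a skew group algebra. An element of $\cA(a,a')_\gamma$ gives a
morphism $(a,E)\to(a',\gamma E)$, natural in $E$. The displayed formula preserves
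$\Gamma$-graded quasi-isomorphisms, so cohomology can be computed in $\cA$.

Let $\cY$ be the dg category with objects $1,\dots,n$, freely generated by arrows
$\xi_{im},\eta_{im}\colon i\to m$ of degree $1$, for $i<m$, with
\[
d\xi_{im}=-\sum_{i<l<m}\xi_{lm}\xi_{il}\,,\qquad
d\eta_{im}=-\sum_{i<l<m}\eta_{lm}\eta_{il}\,.
\]
Give $\xi_{im}$ the $\Gamma$-degree $1$ and $\eta_{im}$ the $\Gamma$-degree
$a_ma_i^{-1}$. Put $Y=\cY\ltimes\cD$ and $s_i(E)=(i,E)$. The functors
$s_i\colon\cD\to Y$ are fully faithful and give a semi-orthogonal decomposition. The
gluing bimodules are finite sums of shifted graphs of autoequivalences. By (F2), $Y$ is
smooth and proper.

We name some of the generators:
\[
(\alpha_m^+,\alpha_m^-)=
\begin{cases}(\xi_{m,m+1},\eta_{m,m+1})&m\text{ odd,}\\
(\eta_{m,m+1},\xi_{m,m+1})&m\text{ even,}\end{cases}
\qquad \omega^+=\eta_{1n}\,,\qquad\omega^-=\xi_{1n}\,.
\]
Write $\alpha^\pm_{im}=\alpha^\pm_{m-1}\cdots\alpha^\pm_i$, which is the identity if
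$i=m$. The complex of words from $i$ to $m>i$ in the letters $\xi$ alone is a tensor
product of $m-i-1$ acyclic two-term complexes. The same is true for $\eta$. Splitting a
word into maximal blocks of one letter and applying the K\"unneth formula, we obtain
\begin{equation}\label{eq:HY}
H^*\cY(i,m)=k\,\alpha^+_{im}\oplus k\,\alpha^-_{im}\qquad(i<m)\,.
\end{equation}
Moreover, a product of two consecutive $\xi$'s or $\eta$'s vanishes in cohomology.

For each sign, let $\cZ^\pm$ be the category with zero differential on the objects
$1,\dots,n$ which is freely generated by \emph{invertible} arrows $\alpha^\pm_m$ and one
further arrow $\omega^\pm$. These have the same degrees as in $\cY$. Define
$j^\pm\colon\cY\to\cZ^\pm$ by sending $\alpha^\pm_m$ and $\omega^\pm$ to themselves and
all other generators to zero. This is a dg functor: $\omega^\pm$ occurs in no
differential, and $\alpha^\pm_m$, $\alpha^\pm_{m+1}$ involve different letters.

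The category $\cZ^\pm\ltimes\cD$ is generated by the objects $(1,E)$. On these it is
obtained from $\cD$ by freely adjoining the loop
$t=(\alpha^\pm_{1n})^{-1}\omega^\pm$. This loop is a natural transformation
$(1,E)\to(1,\mu^\pm E)$, where
\[
\mu^+=(b_{n-2}\cdots b_4b_2)^{-1}a_n[2-n]\,,\qquad
\mu^-=(b_{n-1}\cdots b_3b_1)^{-1}[2-n]\,.
\]
The isomorphisms \eqref{eq:datum} say precisely that $\mu^\pm\simeq\id$. The tensor
category of a bimodule which is flat on both sides depends only on its quasi-isomorphism
class. Hence $\cZ^\pm\ltimes\cD\simeq\cD[t]:=\cD\otimes k[t]$, with $t$ of degree $0$. We
obtain a functor
\[
j=(j^+,j^-)\colon Y\too Z:=\cD[t]\times\cD[t]\,.
\]
By means of $\alpha^\pm_{1i}$ we identify $j^\pm s_i(E)$ with $p_i^\pm(E)\otimes k[t]$.
Here
\begin{equation}\label{eq:p}
p_i^\pm=(\Gamma\text{-degree of }\alpha^\pm_{1i})^{-1}[1-i]\,.
\end{equation}
Then $j^\pm$ sends every $\alpha^\pm_m$ to an identity and every $\alpha^\mp_m$ to zero.

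The formulas for $d\xi$ and $d\eta$ are Maurer--Cartan equations. They define two
functors $\cD\to Y$ with values in twisted complexes:
\[
\ell^+(E)=\Bigl(\bigoplus_i s_i(a_iE),\ \eta\Bigr)\,,\qquad
\ell^-(E)=\Bigl(\bigoplus_i s_i(E),\ \xi\Bigr)\,.
\]
In $j^\mp\ell^\pm$, the terms $(1,2),(3,4),\dots,(n-1,n)$ cancel in pairs. In
$j^\pm\ell^\pm$, the terms $(2,3),\dots,(n-2,n-1)$ cancel and $\omega^\pm$ remains.
Therefore
\begin{equation}\label{eq:ell}
j^\mp\ell^\pm\simeq0\,,\qquad j^\pm\ell^\pm(E)\simeq(E\otimes k[t]/t)[-1]\,.
\end{equation}
Let $Y_0\subset Y$ be the thick subcategory generated by the images of $\ell^+$ and
$\ell^-$.

\begin{lemma}\label{lem:excision}
The functor $j$ induces quasi-isomorphisms on $\Hom(y,y_0)$ and $\Hom(y_0,y)$ for all
$y\in Y$ and $y_0\in Y_0$.
\end{lemma}

\begin{proof}
We may take $y=s_i(E')$ and $y_0=\ell^+(E)$; the case of $\ell^-$ is obtained by
exchanging the letters. It suffices to compute in $\cY$ and $\cZ^+$.

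The complex $\Hom(i,\ell^+)$ is $\bigoplus_{m\geq i}\cY(i,m)$, with differential twisted
by $\eta$. Filter it by $m$. The first page is given by \eqref{eq:HY}, and its
differential is left multiplication by $\eta_{m,m+1}$. This kills the words ending in
$\eta$. For $m<n$, it sends the remaining basis element (the word ending in $\xi$, or the
identity if $m=i$) to the word from $i$ to $m+1$ ending in $\eta$. So the cohomology is
one-dimensional, spanned by the cocycle $\alpha^+_{in}$. On the other side, the
cohomology of $\Hom(i,j^+\ell^+)$ is the cokernel of the injection
$\omega^+\colon\cZ^+(i,1)\to\cZ^+(i,n)$. This is also one-dimensional and spanned by
$\alpha^+_{in}$.

For $\Hom(\ell^+,i)$ the same argument applies, with right multiplication. Both sides are
then spanned by $\alpha^+_{1i}$.
\end{proof}

\subsubsection*{Step 3: halves}
We call the localization $P=Y/Y_0$ the \emph{half} attached to the monodromy datum. It is
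smooth by (F2). Put $z=t^{-1}$ and $L=\cD[z^{\pm1}]\times\cD[z^{\pm1}]$. By
\eqref{eq:ell} and Lemma~\ref{lem:excision}, $j$ identifies $Y_0$ with the subcategory
$Z_0\subset Z$ of $t$-torsion objects. We obtain a morphism of localization sequences
\begin{equation}\label{eq:ladder}
\begin{array}{ccccc}
Y_0&\too&Y&\too&P\\
\downarrow{\scriptstyle\simeq}&&\downarrow{\scriptstyle j}&&\downarrow{\scriptstyle j}\\
Z_0&\too&Z&\too&L\,.
\end{array}
\end{equation}
By Drinfeld's description of dg quotients \cite{Drinfeld}, the fibre of
$\Hom_Y(y,y')\to\Hom_P(y,y')$ is
$\Hom_Y(-,y')\otimes^{\mathbf L}_{Y_0}\Hom_Y(y,-)$. The same holds in the second row. By
Lemma~\ref{lem:excision}, the right-hand square of \eqref{eq:ladder} is thus homotopy
cartesian on morphism complexes.

Choose a generator $E_0$ of $\cD$, so that $G=\bigoplus_is_i(E_0)$ generates $P$. Put
\[
W=\prod_\pm H^*\End_\cD\Bigl(\bigoplus_ip_i^\pm E_0\Bigr)\,.
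\]
This algebra is finite-dimensional, and $H^*\End_L(jG)=W[z^{\pm1}]$.

\begin{lemma}\label{lem:half}
\begin{itemize}
\item[(i)] The functor $s_1\colon\cD\to P$ has endomorphisms $\zeta^+,\zeta^-$ with
$j\zeta^+=(z,0)$ and $j\zeta^-=(0,z)$.
\item[(ii)] The map $H^*\End_P(G)\to W[z^{\pm1}]$ is injective. Its image is
$W_0\oplus zW[z]$ for a subalgebra $W_0\subset W$.
\item[(iii)] The functor $j\colon P\to L$ is a localization. Its kernel is generated by
$\kappa=\cone(z\colon G\to G)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We treat the sign $+$; the other sign is symmetric. Let $\ell'\subset\ell^+$ be the
subcomplex formed by the terms $i\geq2$. Since $\ell^+$ vanishes in $P$, the connecting
morphism $s_1\to\ell'[1]$ is invertible there. Composing its inverse with the inclusion of
the last term gives a morphism of functors $\vartheta\colon s_na_n[1]\to s_1$. Under
$j^+$, the terms $2,\dots,n-1$ of $\ell'$ cancel and the connecting morphism becomes
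$\omega^+$. So $j^+\vartheta=(\omega^+)^{-1}$. Under $j^-$, the last term lies in the
acyclic summand $(n-1,n)$ of $\ell'$. So $j^-\vartheta=0$. Now take for $\zeta^+$ the
composite
\[
s_1\simeq s_1\mu^+\xrightarrow{\ \alpha^+_{1n}\ }s_na_n[1]\xrightarrow{\ \vartheta\ }s_1\,.
\]

(ii) By \eqref{eq:HY}, the map $H^*\End_Y(G)\to H^*\End_Z(jG)=W[t]$ is injective, and its
image $W_0$ lies in $W$. The cartesian square gives a sequence
\[
H^*\End_Y(G)\too H^*\End_P(G)\oplus W[t]\too W[z^{\pm1}]
\]
which is exact in the middle. Hence $H^*\End_P(G)$ embeds into $W[z^{\pm1}]$, and meets
$W[t]$ exactly in $W_0$. It remains to see that it contains $zW$, since then it contains
$zW[z]$. Let $f\in H^*\cD(p_i^+E_0,p_m^+E_0)$. Compose $\alpha^+_{in}$, $\vartheta$,
$s_1(f)$ and $\alpha^+_{1m}$, in this order, each evaluated on the appropriate object of
$\cD$. The result is a morphism $s_iE_0\to s_mE_0$ with image $(zf,0)$. The other factor of
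$W$ is treated in the same way.

(iii) By (ii), $z$ is a central element of $H^*\End_P(G)$, and inverting it gives
$W[z^{\pm1}]$. In $\Ind P$, the telescope of $z\colon G\to G$ is right orthogonal to
$\kappa$, by centrality. The cone of the map from $G$ to this telescope lies in the
localizing subcategory generated by $\kappa$. So the telescope computes morphisms into $G$
in $P/\langle\kappa\rangle$. It follows that $P/\langle\kappa\rangle\to L$ is fully
faithful. It is an equivalence because $jG$ generates $L$.
\end{proof}

\subsubsection*{Step 4: gluing two halves}
The next lemma is a form of the usual ghost argument; compare \cite{Rouquier}.

\begin{lemma}\label{lem:ghost}
Let $A$ be a smooth dg algebra with $H^*A$ graded noetherian. Then every dg $A$-module $M$
with finitely generated cohomology is perfect.
\end{lemma}

\begin{proof}
By smoothness, $M$ is a retract of an extension, in some finite number $m$ of steps, of
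finite sums of shifts of the free module $M\otimes_kA$. Hence any composite
$M=M_0\to\dots\to M_m$ of $m$ maps which vanish on cohomology is zero. Choose $M_{i+1}$ to
be the cone of a map from a finite free module onto the cohomology of $M_i$. This is
possible at each stage because $H^*A$ is noetherian. Then $M$ is a retract of the fibre of
$M\to M_m$, which is perfect.
\end{proof}

Let $\iota$ be the involution of $L$ given by $z\mapsto z^{-1}$ on both factors.

\begin{proposition}\label{prop:glue}
Let $j_1\colon P_1\to L$ and $j_2\colon P_2\to L$ be the halves attached to two monodromy
data on $\cD$. Let $\cC=P_1\times_LP_2$ be the fibre product of $j_1$ and $\iota j_2$. Then
$\cC$ is smooth and proper, and there is a triangle
\begin{equation}\label{eq:MV}
U(\cC)\too U(P_1)\oplus U(P_2)\xrightarrow{(j_1,\,-\iota j_2)}U(L)
\xrightarrow{\ \partial\ }U(\cC)[1]\,.
\end{equation}
\end{proposition}

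\begin{proof}
Write $G_a,\kappa_a\in P_a$ for the objects of Lemma~\ref{lem:half}.

\emph{Generators.} We argue as in Zariski descent \cite{TT}. Put
$\widehat\cC=\Ind P_1\times_{\Ind L}\Ind P_2$. An object of $\widehat\cC$ with compact
components is compact. Since $j_as_1E_0$ is the constant object $(E_0,E_0)$ for $a=1,2$, we
have three objects
\[
g_0=(s_1E_0,s_1E_0)\,,\qquad(\kappa_1,0)\,,\qquad(0,\kappa_2)
\]
of $\cC$. If $M=(M_1,M_2)\in\widehat\cC$ is right orthogonal to the last two, then each
$M_a$ is local for the localization $P_a\to L$. In that case
$\Hom(g_0,M)=\Hom_L((E_0,E_0),j_1M_1)$, which vanishes only if $M=0$. So these objects
generate $\cC$, and $\widehat\cC=\Ind\cC$.

The projection $\widehat\cC\to\Ind P_2$ has the fully faithful right adjoint
$M\mapsto(j_1^R\iota j_2M,M)$, and its kernel is generated by $(\kappa_1,0)$. Thus
$\cC\to P_2$ is a localization with the same kernel as $P_1\to L$. This gives
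\eqref{eq:MV}.

\emph{Properness.} By Lemma~\ref{lem:half}(ii), $H^*\End(G_a)$ is a finitely generated
$k[z]$-module. So the morphisms between $\kappa_a$ and any object of $P_a$, in either
direction, have finite-dimensional total cohomology. This deals with the last two
generators. The complex $\End(g_0)$ is the fibre of
\[
\End_{P_1}(s_1E_0)\oplus\End_{P_2}(s_1E_0)\too\End_L((E_0,E_0))\,.
\]
The cohomology of the target is $W'[z^{\pm1}]$ with $W'$ finite-dimensional. By
Lemma~\ref{lem:half}(ii), the cohomology of the first summand maps injectively onto a
subspace between $zW'[z]$ and $W'[z]$. That of the second maps injectively onto a subspace
between $tW'[t]$ and $W'[t]$. So the kernel and cokernel are finite-dimensional.

\emph{Smoothness.} The cartesian square defining $\widehat\cC$ remains cartesian after
tensoring with $\Ind$ of any category, since the latter is dualizable. Hence a
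$\cC$-bimodule is perfect as soon as its four localizations to the categories
$P_a^\op\otimes P_b$ are perfect. For $a=b$, the diagonal bimodule localizes to the diagonal
of $P_a$, which is perfect. For $a\neq b$, the formula for the right adjoint shows that it
localizes to $\Hom_L(j_1-,\iota j_2-)$ or to $\Hom_L(\iota j_2-,j_1-)$.

Evaluate the first of these on $G_1$ and $G_2$; the second is symmetric. We get a module
over the smooth dg algebra $\End(G_1)^\op\otimes\End(G_2)$. The cohomology of this algebra
is finite over a central polynomial ring in two variables, so it is noetherian. The
cohomology of the module is a finite free $k[z^{\pm1}]$-module, on which the two variables
act as $z$ and $z^{-1}$. It is therefore finitely generated, and Lemma~\ref{lem:ghost}
applies.
\end{proof}

\subsubsection*{Step 5: the motive of a half}
Mayer--Vietoris for $\bbP^1$ gives Bass's decomposition
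\[
U(k[z^{\pm1}])=\one\oplus\one[1]\oplus\mathsf N_z\oplus\mathsf N_t\,.
\]
Here $\mathsf N_z$ is the kernel of the evaluation at $0$ on $U(k[z])$, and similarly for
$\mathsf N_t$. The summand $\one[1]$ is embedded by the class of the unit $t$ in $K_1$. The
involution $z\mapsto z^{-1}$ acts by $1$ and $-1$ on the first two summands and exchanges the
last two. Put $V=U(\cD)$. Then $U(L)$ is the sum of two copies of
$V\oplus V[1]\oplus(V\otimes\mathsf N_z)\oplus(V\otimes\mathsf N_t)$. Denote by
\[
c^\pm\colon U(L)\to V\,,\qquad r^\pm\colon U(L)\to V[1]
\]
the projections, and put $r=(r^+,r^-)$. We have $c^\pm\iota=c^\pm$ and $r\iota=-r$.

\begin{lemma}\label{lem:motive}
Let $j\colon P\to L$ be a half.
\begin{itemize}
\item[(i)] For every $m$ we have $(b_m-1)\,r^\pm j=0$.
\item[(ii)] Let $e\colon V\to T$ be a morphism in $\Mloc$ with $eb_m=e$ for all $m$. Then
there is a morphism $o\colon V[1]^{\oplus2}\to T$ such that $(ec^--ec^++or)\,j=0$.
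\end{itemize}
\end{lemma}

\begin{proof}
Since $k[z]$ is a free algebra, the pair $(s_1,\zeta^+)$ defines a functor $\cD[z]\to P$. Its
composite with $j^+$ is the inclusion $\cD[z]\to\cD[z^{\pm1}]$. Its composite with $j^-$
factors through the evaluation at $z=0$. The analogous statement holds for $\zeta^-$. Hence
\begin{equation}\label{eq:nil}
\text{both inclusions }V\otimes\mathsf N_z\to U(L)\text{ factor through }j\,.
\end{equation}

(i) Consider the composite
\[
\beta\colon U(L)\too U(Z_0)[1]\simeq U(Y_0)[1]\too U(Y)[1]=V[1]^{\oplus n}\,,
\]
where the last identification is given by the $s_i$. By \eqref{eq:ladder} we have
$\beta j=0$. The morphism $\beta$ vanishes on the summands $V$ and $V\otimes\mathsf N_t$,
because they come from $U(Z)$. It vanishes on the summands $V\otimes\mathsf N_z$ by
\eqref{eq:nil}. The boundary of $t\in K_1(k[t^{\pm1}])$ is the class of $k[t]/t$, up to
sign. So by \eqref{eq:ell}, on the two summands $V[1]$ the morphism $\beta$ is given, up to a
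common sign, by $\ell^+=(a_i)_i$ and $\ell^-=(1)_i$. The equation $\beta j=0$ now reads
\[
a_i\,r^+j+r^-j=0\qquad(1\leq i\leq n)\,.
\]
As $a_1=1$, we get $r^-j=-r^+j$ and $a_ir^+j=r^+j$ for all $i$. The claim follows, since
$b_m=a_{m+1}a_m^{-1}$.

(ii) By \eqref{eq:p}, we have $ep_i^+=(-1)^{i-1}e=ep_i^-$. So the restriction of $ec^--ec^+$
to $U(Z)$ vanishes on $U(Y)$. Diagram \eqref{eq:ladder} yields a triangle
\[
U(Y)\too U(P)\oplus U(Z)\too U(L)\too U(Y)[1]\,.
\]
Hence there is $\rho\colon U(L)\to T$ with $\rho j=0$ which agrees with $ec^--ec^+$ on $U(Z)$.
In particular $\rho$ vanishes on the summands $V\otimes\mathsf N_t$. It vanishes on the
summands $V\otimes\mathsf N_z$ by \eqref{eq:nil}. So $\rho$ has the required form.
\end{proof}

\subsubsection*{Step 6: realizing cones}

\begin{proposition}\label{prop:key}
Let $\varphi$ be an autoequivalence of a smooth proper category $\cB$, and let
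$\pi\colon U(\cB)\to T$ be the cone of $1-\varphi\colon U(\cB)\to U(\cB)$. There are a smooth
proper category $\cC$ and morphisms
\[
U(\cB)\xrightarrow{\ g\ }U(\cC)[1]\xrightarrow{\ \bar\rho\ }T
\]
such that $g(1-\varphi)=0$ and $\bar\rho g=\pi$.
\end{proposition}

\begin{proof}
We use the notation of Proposition~\ref{prop:shift}. Put $N=2h+4$ and $n=4h+10$, so that
$4N=2n-4$. Let
\[
\cD'=\cD_0^{\otimes N}\otimes\cB\otimes\perf(\bbP^1)\,.
\]
Let $f_i$ and $g_i$ act diagonally on $\cD_0^{\otimes N}$, let $\varphi$ act on $\cB$, and let
$\lambda=\cO(1)\otimes-$ act on $\perf(\bbP^1)$. Take for $b_1,\dots,b_{n-1}$ the sequence
\begin{gather*}
\varphi,\ \id,\ \varphi^{-1},\ \id,\qquad\lambda,\ \id,\ \lambda^{-1},\ \id,\\
f_1,\ g_1,\ f_1^{-1},\ g_1^{-1},\quad\dots,\quad f_h,\ g_h,\ f_h^{-1},\ g_h^{-1},\qquad[2-n]\,.
\end{gather*}
The product of the terms of odd index is $[2-n]$, and that of the terms of even index is
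$\id$. The product of all terms is $[2-n][4N]=[n-2]$. So \eqref{eq:datum} holds; let $P'$ be
the associated half.

Let $\rk\colon U(\bbP^1)\to\one$ be the restriction to a rational point, and let
$\chi\colon U(\bbP^1)\to\one$ be induced by $\mathbf R\Gamma$. Then $\rk\lambda=\rk$ and
$\rk=\chi(\lambda-1)$. The morphism $e'=v^{\otimes N}\otimes\pi\otimes\rk\colon U(\cD')\to T$ is
invariant under all the $b_m$. Let $o'$ be attached to it by Lemma~\ref{lem:motive}(ii).

We need one morphism which vanishes on both halves, although the residue terms $o$ of the two
halves need not match. A second projective line absorbs the discrepancy. Put
$\cD=\cD'\otimes\perf(\bbP^1)$, and let $\sigma$ be the involution which exchanges the two
factors $\perf(\bbP^1)$. Let $P_1=P'\otimes\perf(\bbP^1)$ be the half attached to the
$b_m\otimes\id$. Let $P_2$ be the half attached to their conjugates under $\sigma$; thus
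$P_2=P_1$ and $j_2=\sigma j_1$. Let $\cC$ be their gluing, which is smooth and proper by
Proposition~\ref{prop:glue}. Put
\[
e=e'\otimes\rk\,,\qquad o_1=o'\otimes\rk\,,\qquad o_2=-o_1\sigma\,,\qquad
\rho=ec^--ec^++(o_1+o_2)\,r\,.
\]
By the choice of $o'$, we have $(ec^--ec^++o_1r)j_1=0$. The morphism $o_2$ factors through
$\rk=\chi(\lambda-1)$ applied to the \emph{first} projective line, and there $\lambda=b_5$. So
$o_2rj_1=0$ by Lemma~\ref{lem:motive}(i), and therefore $\rho j_1=0$. Since $e\sigma=e$ and
$r\iota=-r$, we have $\rho\iota\sigma=\rho$. Hence also $\rho\iota j_2=0$. By \eqref{eq:MV} we
can write $\rho=\bar\rho\,\partial$.

Let $\mathrm{in}\colon V\to U(L)$ be the inclusion of the summand on which $c^-$ is the
identity. Put
\[
x'=x^{\otimes N}\otimes\id\otimes[\cO]\otimes[\cO]\colon U(\cB)\too V\,,\qquad
g=\partial\circ\mathrm{in}\circ x'\,.
\]
Then $\bar\rho g=ex'=\pi$. By \eqref{eq:p} we have $p_1^\pm=\id$, $p_2^+=[-1]$ and
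$p_2^-=b_1^{-1}[-1]$. Therefore $j_1(s_1+s_2)=\mathrm{in}\circ(1-b_1^{-1})$, and so
$\partial\circ\mathrm{in}\circ(1-b_1)=0$. As $b_1x'=x'\varphi$, this gives $g(1-\varphi)=0$.
\end{proof}

Every cone can be reduced to a cone of this special kind.

\begin{proposition}\label{prop:serre}
Let $\cA$ and $\cB$ be smooth and proper, and let $f\colon U(\cA)\to U(\cB)$ be any morphism.
There is a smooth proper category $\cT$ such that $\cone(f)$ is a direct summand of the cone of
$1-\bbS_\cT\colon U(\cT)\to U(\cT)$.
\end{proposition}

\begin{proof}
By (F1), $f$ is induced by a functor $F\colon\cA\to\cB$. Let $\cT$ be the upper triangular gluing
of $\cT_1=\cT_2=\cB$ and $\cT_3=\cT_4=\cA$, with inclusions $i_a$, defined by
\[
\Hom(i_aE,i_bE')=\Hom(E,F_{ab}E')\quad(a<b)\,,\qquad\Hom(i_aE,i_bE')=0\quad(a>b)\,.
\]
Here $F_{12}=\id\oplus\bbS_\cB[1]$, $F_{34}=\id\oplus\bbS_\cA[1]$, $F_{24}=F$, and the other
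$F_{ab}$ are zero. No compositions need to be specified, and $\cT$ is smooth and proper by (F2).

Write $(-)^L$ and $(-)^R$ for left and right adjoints. For $a<b$ we have $i_a^Ri_b=F_{ab}$,
$i_b^Li_a=F_{ab}^L$ and $i_b^Ri_a=i_a^Li_b=0$. So both
$(i_b)_b\colon\bigoplus U(\cT_b)\to U(\cT)$ and $(i_a^R)_a\colon U(\cT)\to\bigoplus U(\cT_a)$ are
isomorphisms. Serre duality gives $i_a^R\bbS_\cT\simeq\bbS_{\cT_a}i_a^L$. Hence $1-\bbS_\cT$ is
represented by the matrix with entries $i_a^Ri_b-\bbS_{\cT_a}i_a^Li_b$. Put $m=1-\bbS_\cB$,
$m'=1-\bbS_\cA$ and $f'=-\bbS_\cA F^L$. Since $-\bbS(1-\bbS^{-1})=1-\bbS$, this matrix is the first
one below:
\[
\begin{pmatrix}m&m&0&0\\m&m&0&f\\0&0&m'&m'\\0&f'&m'&m'\end{pmatrix}
\qquad\rightsquigarrow\qquad
\begin{pmatrix}m&0&0&0\\0&0&0&f\\0&0&m'&0\\0&f'&0&0\end{pmatrix}.
\]
The second is obtained by subtracting the first column from the second and the third from the
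fourth, and then doing the same with the rows. Its cone contains $\cone(f)$ as a direct summand.
\end{proof}

\subsubsection*{Step 7: conclusion}
Let $\cP\subset\KMMloc$ be the full subcategory of direct summands of motives of smooth proper
categories. It is closed under finite sums, summands and duals. By (F1), $R\Phi$ is fully faithful
with essential image $\cP$. To prove (i) we must show that $\cP$ is closed under shifts and cones.

Apply Proposition~\ref{prop:key} with $\varphi=\id$. Then $\pi$ is a split monomorphism, and hence
so is $g$. Thus $U(\cB)[-1]\in\cP$ for every smooth proper $\cB$. By duality,
$U(\cB)[1]\in\cP$ as well. So $\cP$ is closed under shifts.

Now let $\varphi$ be arbitrary, and let $\epsilon\colon T\to U(\cB)[1]$ be the connecting morphism.
Since $g(1-\varphi)=0$, we can write $g=\bar g\pi$. Then $(1-\bar\rho\bar g)\pi=0$, so
$1=\bar\rho\bar g+\psi\epsilon$ for some $\psi\colon U(\cB)[1]\to T$. This exhibits $T$ as a retract
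of $U(\cC)[1]\oplus U(\cB)[1]$, and so $T\in\cP$. By Proposition~\ref{prop:serre}, $\cP$ contains the
cone of every morphism $U(\cA)\to U(\cB)$ between motives of smooth proper categories. Any morphism
in $\cP$ is a direct summand of such a morphism. This proves (i).

For (ii), recall from \cite[\S4]{Weight} that $\Hom_{\KMM}(\Phi\cA,\Phi\cB[-m])$ is
$K_m(\cA^\op\otimes\cB)$ for $m\geq0$. Hence, for $M$ and $M'$ in the heart,
\begin{equation}\label{eq:compare}
R\colon\Hom(M,M'[-m])\xrightarrow{\ \sim\ }\Hom(RM,RM'[-m])\qquad(m\geq0)\,.
\end{equation}
By (i), there is an object $S$ in the heart with $RS\simeq\one[1]$. It is invertible, because $R\Phi$
is a monoidal equivalence. By \eqref{eq:compare}, the isomorphism $\one[1]\simeq RS$ lifts to a
morphism $\tau\colon\one[1]\to S$. We view it as a morphism $\one\to Q:=S[-1]$. Let $\mathcal I$ be
the thick $\otimes$-ideal generated by its cone, so that $R(\mathcal I)=0$.

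For any $M,M'\in\KMM$, the functor $R$ is bijective on $\Hom(M,M'\otimes Q^{\otimes m})$ when
$m\gg0$. Indeed, this follows from \eqref{eq:compare} if $M$ and $M'$ are shifts of objects of the
heart, and the general case follows by the five lemma. We draw two consequences. First, every
morphism $RM\to RM'$ is a fraction with denominator $M'\otimes\tau^{\otimes m}$. So the induced
functor $\KMM/\mathcal I\to\KMMloc$ is full. Second, if $RM=0$, then $M\otimes\tau^{\otimes m}=0$ for
$m\gg0$. Then $M[1]$ is a summand of $M\otimes\cone(\tau^{\otimes m})$, and so $M\in\mathcal I$. A
full triangulated functor which kills no nonzero object is faithful. Our functor is essentially
surjective by (i), and this proves (ii).

For (iii), suppose that such a weight structure exists. The two classes which define it are closed
under retracts. By (i), all the shifts $\one[m]$ then lie in one bounded range of weights. Hence
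$\one$ has both weights $\geq0$ and weights $\leq-1$. Orthogonality gives $\Hom(\one,\one)=0$,
whereas this group is $K_0(k)=\bbZ$. \qed

\subsection*{Proof of Theorem~\ref{thm:K}}
By Theorem~\ref{thm:main}(i), choose $\cC_m$ such that $\one[-m]$ is a summand of $U(\cC_m)$. Then
$K_{-m}(\cC_m)=\Hom(\one,U(\cC_m)[m])$ has the summand $\Hom(\one,\one)=\bbZ$. Likewise
$K_0(\cC_m^\op\otimes\cB)=\Hom(U(\cC_m),U(\cB))$ has the summand
$\Hom(\one[-m],U(\cB))=K_{-m}(\cB)$. This proves (i) and (ii).

A fully faithful quasi-functor $\cC_m\to\perf(X)$ has an adjoint by (F2). It would therefore make
$K_{-m}(\cC_m)$ a summand of $K_{-m}(X)$, which is zero because $X$ is regular. This proves (iii).
Finally, a stable $\infty$-category with a bounded $t$-structure has vanishing $K_{-1}$ \cite{AGH},
and this gives (iv). \qed

\subsection*{Proof of Theorem~\ref{thm:conj}}
(i) The unit $2\in k^\times=K_1(k)$ defines a morphism $\{2\}\colon\one[1]\to\one$ of infinite order.
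Let $T$ be its cone. By Theorem~\ref{thm:main}(i), $T$ is a summand of $U(\cC)$ for some smooth proper
$\cC$. Let $\alpha\in K_0(\cC)$ be the composite $\one\to T\to U(\cC)$.

For $y\in K_0(\cC)$, the integer $\chi(y,\alpha)$ is the composite of $\alpha$ with a morphism
$U(\cC)\to\one$. It therefore annihilates $\{2\}$, so it is zero. Thus $\alpha$ is numerically
trivial. The mixed complex is a localizing invariant which commutes with filtered colimits, so $HH$ and
$HP$ define triangulated functors on $\KMMloc$. Since $HH_{-1}(k)=HP_{-1}(k)=0$, the morphism
$\one\to T$ is injective on $HH_0$ and on $HP_0$. So the Chern character of $\alpha$ is nonzero in
$HP_0(\cC)$, which contradicts $D_{\mathrm{nc}}(\cC)$. It is also nonzero in $HH_0(\cC)$. By the
K\"unneth formula, $\alpha$ is not $\otimes$-nilpotent, even rationally, which contradicts
$V_{\mathrm{nc}}(\cC)$.

(ii) Choose $\cC$ such that $\one[1]$ is a summand of $U(\cC)$. Topological Hochschild homology, with
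values in cyclotomic spectra, is a localizing invariant which commutes with filtered colimits
\cite{BM,NS}. Hence $THH(k)[1]$ is a cyclotomic summand of $THH(\cC)$. The cyclotomic Frobenius is
built from the two natural maps $\mathrm{can},\varphi_p\colon TC^-\to TP$. So it preserves the
resulting line $TP_0(k)[1/p]$ in $TP_1(\cC)[1/p]$. Both maps are unital on $\pi_0TC^-(k)=W(k)$.
Therefore the eigenvalue on this line is $1$, or another integral power of $q$ if the Frobenius is
normalized by a Tate twist. Its absolute value is not $q^{1/2}$. \qed

\begin{thebibliography}{99}

\bibitem{AGH} B.~Antieau, D.~Gepner and J.~Heller, \emph{$K$-theoretic obstructions to bounded
$t$-structures}. Invent. Math. \textbf{216} (2019).

\bibitem{BMT} M.~Bernardara, M.~Marcolli and G.~Tabuada, \emph{Some remarks concerning Voevodsky's
nilpotence conjecture}. J. Reine Angew. Math. \textbf{738} (2018).

\bibitem{Blanc} A.~Blanc, \emph{Topological $K$-theory of complex noncommutative spaces}.
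arXiv:1211.7360.

\bibitem{BM} A.~Blumberg and M.~Mandell, \emph{Localization theorems in topological Hochschild homology
and topological cyclic homology}. Geom. Topol. \textbf{16} (2012).

\bibitem{Bondarko} M.~Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral
sequences, and complexes (for motives and in general)}. J. K-Theory \textbf{6} (2010).

\bibitem{CT} D.-C.~Cisinski and G.~Tabuada, \emph{Symmetric monoidal structure on non-commutative
motives}. arXiv:1001.0228.

\bibitem{Drinfeld} V.~Drinfeld, \emph{DG quotients of DG categories}. J. Algebra \textbf{272} (2004).

\bibitem{Efimov} A.~Efimov, \emph{Rigidity of the category of localizing motives}. arXiv:2510.17010.

\bibitem{Fontes} E.~Fontes, \emph{Weight structures and the algebraic $K$-theory of stable
$\infty$-categories}. arXiv:1812.09751.

\bibitem{HKK} F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}.
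Publ. Math. IH\'ES \textbf{126} (2017).

\bibitem{Kartal} Y.~B.~Kartal, \emph{Dynamical invariants of mapping torus categories}. Adv. Math.
\textbf{389} (2021).

\bibitem{Lee} H.~Lee, \emph{Homological mirror symmetry for open Riemann surfaces from pair-of-pants
decompositions}. arXiv:1608.04473.

\bibitem{LS} V.~Lunts and O.~Schn\"urer, \emph{Smoothness of equivariant derived categories}. Proc. Lond.
Math. Soc. \textbf{108} (2014).

\bibitem{HA} J.~Lurie, \emph{Higher Algebra}. 2017.

\bibitem{Mamaev} D.~Mamaev, \emph{Fukaya categories of surfaces with DG coefficients}. arXiv:2610.36119.

\bibitem{MT} M.~Marcolli and G.~Tabuada, \emph{Noncommutative numerical motives, Tannakian structures, and
motivic Galois groups}. J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem{Mukai} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard
sheaves}. Nagoya Math. J. \textbf{81} (1981).

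\bibitem{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}. Acta Math. \textbf{221}
(2018).

\bibitem{OrlovAb} D.~Orlov, \emph{Derived categories of coherent sheaves on abelian varieties and
equivalences between them}. Izv. Math. \textbf{66} (2002).

\bibitem{Orlov} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}.
arXiv:1402.7364.

\bibitem{PS} J.~Pascaleff and N.~Sibilla, \emph{Fukaya categories of higher-genus surfaces and pants
decompositions}. arXiv:2103.03366.

\bibitem{Rouquier} R.~Rouquier, \emph{Dimensions of triangulated categories}. J. K-Theory \textbf{1}
(2008).

\bibitem{Seidel} P.~Seidel, \emph{Some speculations on pairs-of-pants decompositions and Fukaya
categories}. arXiv:1004.0906.

\bibitem{Shklyarov} D.~Shklyarov, \emph{Hirzebruch--Riemann--Roch-type formula for DG algebras}. Proc. Lond.
Math. Soc. \textbf{106} (2013).

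\bibitem{Weight} G.~Tabuada, \emph{Weight structure on noncommutative motives}. arXiv:1111.6892.

\bibitem{Weil} G.~Tabuada, \emph{Noncommutative Weil conjecture}. arXiv:1808.00950.

\bibitem{TT} R.~Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived
categories}. The Grothendieck Festschrift, Vol.~III, Birkh\"auser, 1990.

\end{thebibliography}

\end{document}
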